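\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PV}{\mathbb P(V)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\SL}{\mathrm{SL}}

\title[Selflessness from rapid decay or linearity]{Selflessness for groups with rapid decay\\ and for twisted linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nontrivial finitely generated group with the rapid decay property has a selfless reduced $C^*$-algebra if and only if it is ICC. We also treat every nonamenable group whose finitely generated subgroups embed in finite products of linear groups and groups with rapid decay. A reduced twisted $C^*$-algebra of such a group is selfless if and only if it is simple and has a unique trace. No assumption on the amenable radical is made. The free element is a random Gaussian sum, which we analyse on a modified symmetric Fock space.
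\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group and $\sigma$ a normalized $\mathbb T$-valued $2$-cocycle. The algebra $C_r^*(\Gamma,\sigma)$ is generated by the unitaries $\lambda(g)\delta_h=\sigma(g,h)\delta_{gh}$ on $\ell^2\Gamma$. It carries a canonical faithful trace $\tau$. By a trace we always mean a tracial state.

A unital $C^*$-algebra $A\ne\C$ with a faithful trace $\tau$ is \emph{selfless} if, for some $C^*$-probability space $(B,\varphi)$ with $B\neq\C$ and some ultrafilter $\mathcal U$, the diagonal map $A\to A^{\mathcal U}$ extends to a state-preserving embedding of the reduced free product $(A,\tau)*(B,\varphi)$. This notion is due to Robert \cite[Theorem 2.6]{Ro}. It implies simplicity, uniqueness of the trace, stable rank one and strict comparison \cite[Theorem 3.1]{Ro}. Whether $C_r^*(\Gamma)$ is selfless for every nontrivial $C^*$-simple group $\Gamma$ is Problem XCI of \cite{STW}; see \cite{Be} for its current status.

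\subsection*{Previous results}
Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP} proved selflessness for groups that have rapid decay (RD) and are also mixed-identity-free in a quantitative sense. Vigdorovich \cite{V1} verified the second condition for cocompact lattices in $\mathrm{PSL}_3$ over local fields of characteristic zero, and so obtained the first higher-rank lattices with selfless algebras.

Ozawa \cite{Oz} introduced a ping-pong condition, PHP, which implies selflessness. It holds for Zariski-dense subgroups of $\mathrm{PSL}_d(\R)$ and for acylindrically hyperbolic groups with trivial finite radical. The best result for linear groups is due to Vigdorovich \cite{V2}: \emph{if $\Gamma\neq\{e\}$ is linear with trivial amenable radical, then $C_r^*(\Gamma,\sigma)$ is selfless for every $\sigma$.} The twisted case uses \cite{FKOP}.

For groups with RD, selflessness has been proved under additional geometric hypotheses, for example for free cocompact actions on $\widetilde A_2$-buildings \cite{LLV}. Without such hypotheses, the best result I know is that of Barnett, Gondek and Kalantar \cite{BGK}: \emph{RD and trivial amenable radical imply $C^*$-simplicity.}

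\subsection*{New results}
Let $\cC$ be the class of groups all of whose finitely generated subgroups embed in a product
\[
L_1\times\dots\times L_m\times R,
\]
where each $L_i$ is linear over some field and $R$ is a finitely generated group with RD. The factors, fields and dimensions may depend on the subgroup.

\begin{mainthm}\label{A}
Let $\Gamma\in\cC$ be nonamenable and let $\sigma$ be any $2$-cocycle. Then $C_r^*(\Gamma,\sigma)$ is selfless if and only if it is simple and has a unique trace. In particular, if $\Gamma\in\cC$ is nontrivial and $C^*$-simple, then $C_r^*(\Gamma,\sigma)$ is selfless for every $\sigma$.
\end{mainthm}

\begin{mainthm}\label{B}
Let $\Gamma$ be a finitely generated group with RD.
\begin{enumerate}
\item If $\Gamma$ is nonamenable, then $C_r^*(\Gamma,\sigma)$ is selfless if and only if the twisted group von Neumann algebra $L(\Gamma,\sigma)$ is a factor.
\item If $\Gamma\ne\{e\}$, then $C_r^*(\Gamma)$ is selfless if and only if $\Gamma$ is ICC, that is, all its nontrivial conjugacy classes are infinite.
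\end{enumerate}
\end{mainthm}

The other four conclusions of \cite[Theorem 1.1]{V1} follow from selflessness as in \cite[\S7]{V1}. They are stable rank one, strict comparison, uniqueness of the unital embedding of the Jiang--Su algebra, and the description of the Cuntz semigroup.

A linear group with trivial amenable radical is $C^*$-simple \cite{BKKO}, so Theorem~\ref{A} contains the theorem of \cite{V2} quoted above. To my knowledge, the theorems are new in the following three respects.

\begin{itemize}
\item They settle Problem XCI for all groups with RD. The quantitative mixed-identity-free hypothesis of \cite{AGKP,V1} is replaced by the necessary condition ICC, and the conclusion of \cite{BGK} is improved from simplicity to selflessness.
\item They settle Problem XCI for all locally linear groups, and for all subgroups of products of linear groups and groups with RD.
\item For nonamenable linear groups, they replace triviality of the amenable radical in \cite{V2} by a necessary and sufficient condition.
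\end{itemize}

To illustrate the last point, let $\theta$ be irrational and let $\Lambda\le\SL_2(\Z)$ be a nonabelian free group. The crossed product $A_\theta\rtimes_r\Lambda$ of the rotation algebra is a twisted algebra of the linear group $\Z^2\rtimes\Lambda$, whose amenable radical is $\Z^2$. It is simple with a unique trace by \cite{BK}, so it is selfless.

Amenable finitely generated groups with RD are virtually nilpotent. For infinite such groups, the equivalence in Theorem~\ref{B}(1) is due to Omland \cite{Om}. That equivalence therefore now holds for every infinite finitely generated group with RD.

We do not settle Problem XCI in general. Our method also does not give the \emph{complete} selflessness obtained in \cite{Oz,V2}.

\subsection*{Method and credits}
We show that a random Gaussian combination of group elements is nearly a semicircular element free from $C_r^*(\Gamma,\sigma)$. Its moments up to a high order are those of $T+T^*$, where $T$ nearly satisfies the Toeplitz relations. A separate inequality converts these moments into operator norms.

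The use of Toeplitz--Pimsner algebras for selflessness is Ozawa's idea \cite{Oz}. The principle that a Gaussian sum behaves freely when its crossing terms are small comes from random matrix theory; see \cite{BBvH}. Rapid decay is used to pass from moments to norms in \cite{AGKP}, and is combined with spectral gap in \cite{AJW}. Other borrowed ideas are credited where they occur.

\subsection*{Conventions and elementary facts}
Finite sets called $S$ are symmetric and contain $e$. We write $A=C_r^*(\Gamma,\sigma)$, $\cA=\operatorname{span}\lambda(\Gamma)$ and $\|x\|_p=\tau(|x|^p)^{1/p}$.

A group $Q=\langle S\rangle$ has \emph{RD with exponent $\gamma$} if, for some constant $c$,
\begin{equation}\label{RD}
\|x\|\le c(1+k)^\gamma\|x\|_2\qquad\text{for all $k$ and all $x\in\C[Q]$ supported in }S^k .
\end{equation}
Taking absolute values of coefficients gives the same inequality for every cocycle. RD passes to finitely generated subgroups with the same exponent. It also passes, with the same exponent, to $Q/N$ for $N$ amenable and normal. To see this, lift $x$ by a length-preserving section and use that $\lambda_{Q/N}$ is weakly contained in $\lambda_Q$. Applying \eqref{RD} to an indicator function gives
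\begin{equation}\label{poly}
|H\cap S^k|\le c^2(1+k)^{2\gamma}\qquad\text{for every amenable subgroup }H\le Q.
\end{equation}
We use the following observation twice.
\begin{enumerate}
\item[(D)] If $w_i\notin\langle w_1,\dots,w_{i-1}\rangle$ for $i=1,\dots,r$, then the $2^r$ products $w_1^{\epsilon_1}\cdots w_r^{\epsilon_r}$ with $\epsilon_i\in\{0,1\}$ are distinct.
\end{enumerate}
Indeed, given an equality of two such products, consider the last index at which the exponents differ.

\section{A criterion for selflessness}

For a finite family $b=(b_i)_{i\in I}$ in $A$ and for $y\in A$, put
\[
\eta_b(y)=\sum_i b_i^*yb_i\in A,\qquad K_b(y)=\sum_{i,j}b_i^*yb_j\otimes e_{ji}\in A\otimes M_I(\C).
\]
Note that the matrix units are transposed. For a finitely supported probability measure $\nu$ on $\Gamma$, let $K_\nu$ be the map associated with the family $(\nu(g)^{1/2}\lambda(g))_g$. For $t\in\Gamma$, define
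\[
\kappa(\nu,t)=\Big\|\sum_{g,h}\sqrt{\nu(g)\nu(h)}\;\lambda(g^{-1}th)\otimes e_{hg}\Big\|,
\]
computed with the \emph{trivial} cocycle. We consider two properties of a group $\Gamma$.

\begin{description}
\item[(Mom)] For every finite $S\subset\Gamma$ there is $C\in\N$ such that $\|x\|\le2\|x\|_{k^C}$ for all cocycles $\sigma$, all $k\ge2$ and all $x\in\cA$ supported in $S^k$.
\item[(Cr)] For every finite $E\subset\Gamma$ there are a finite $S\subset\Gamma$ and probability measures $\nu_k$ on $S^k$ such that $\kappa(\nu_k,t)=O(k^{-n})$ for all $t\in E$ and all $n\in\N$.
\end{description}

\begin{thm}\label{criterion}
Suppose that $\Gamma$ has {\rm(Mom)} and {\rm(Cr)}. If $A=C_r^*(\Gamma,\sigma)$ is simple and has a unique trace, then $A$ is selfless.
\end{thm}

We need three lemmas. The first is the usual Herz majorization.

\begin{lem}\label{herz}
Let $\Lambda\le\Gamma$ contain $t$ and the support of $\nu$. Let $\pi:\Lambda\to Q$ be a homomorphism that is injective on the support of $\nu$. Then $\|K_\nu(\lambda(t))\|\le\kappa(\pi_*\nu,\pi(t))$ for every cocycle on $\Gamma$.
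\end{lem}

\begin{proof}
The norm can be computed on $\ell^2\Lambda$. For $\xi\in\ell^2\Lambda$, define $\bar\xi\in\ell^2Q$ by $\bar\xi(q)=\|\xi|_{\pi^{-1}(q)}\|$. Then $\|\bar\xi\|=\|\xi\|$. The Cauchy--Schwarz inequality on each fibre gives $|\langle\lambda(g)\xi,\zeta\rangle|\le\langle\lambda_Q(\pi(g))\bar\xi,\bar\zeta\rangle$. Apply this to every entry of $K_\nu(\lambda(t))$.
\end{proof}

Let $s$ be a standard semicircular element, viewed in the reduced free product $A*C^*(1,s)$. A \emph{polynomial} will mean a noncommutative polynomial in one self-adjoint variable with coefficients in $\cA$. Its degree is the degree in that variable.

\begin{lem}\label{toeplitz}
For every polynomial $P$ and every $\varepsilon>0$, there are a finite set $F\subset\cA$ and $\delta>0$ with the following property. If $B\supset A$ is a $C^*$-algebra with the same unit, and $T\in B$ satisfies $\|T^*yT-\tau(y)1\|\le\delta$ for all $y\in F$, then
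\[
\|P(T+T^*)\|\le\|P(s)\|+\varepsilon .
\]
\end{lem}

\begin{proof}
We use a consequence of Pimsner's theorem \cite{Pi}; see \cite[\S4.6]{BrO} and \cite{Oz}. The universal $C^*$-algebra generated by $A$ and an element $T$ with $T^*yT=\tau(y)1$ for all $y\in A$ is the reduced free product of $(A,\tau)$ and the Toeplitz algebra with its vacuum state. In this algebra, $A$ and $T+T^*$ generate $A*C^*(1,s)$. So the exact relations imply $\|P(T+T^*)\|\le\|P(s)\|$.

Suppose the lemma fails. Choose a counterexample for each pair $(F,\delta)$ with $1\in F$ and $\delta\le1$. All these counterexamples satisfy $\|T\|\le\sqrt2$. Their ultraproduct along a cofinal ultrafilter satisfies the exact relations on $\cA$, hence on $A$. It also satisfies $\|P(T+T^*)\|\ge\|P(s)\|+\varepsilon$, a contradiction.
\end{proof}

\begin{lem}\label{fock}
Let $a=(a_i)_{i\in I}$ be a finite family in $\cA$, and let $i\mapsto\bar\imath$ be an involution of $I$ with $a_{\bar\imath}=a_i^*$. There is a random self-adjoint element $X\in\operatorname{span}\{a_i\}$ with the following property. For each $p\in\N$ there are a Hilbert space $\cF$, a unit vector $\Omega\in\cF$ and an operator $T\in B(\ell^2\Gamma\otimes\cF)$ such that:
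\begin{enumerate}
\item $\|T^*(y\otimes1)T-\eta_a(y)\otimes1\|\le p\,\|K_a(y)\|$ for all $y\in A$;
\item $\E\,\tau(W(X))=\langle W(T+T^*)(\delta_e\otimes\Omega),\delta_e\otimes\Omega\rangle$ for all polynomials $W$ of degree at most $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(z_i)$ be centred jointly Gaussian variables with $z_{\bar\imath}=\overline{z_i}$ and $\E z_iz_j=\delta_{\bar\imath,j}$. Thus $z_i$ is standard real if $i=\bar\imath$ and standard complex otherwise, and different orbits of the involution are independent. Put $X=\sum_i z_ia_i$.

Recall the bosonic creation operators on the algebraic direct sum $\bigoplus_m\operatorname{Sym}^m(\C^I)$. On level $m$ they are given by $c_i\xi=\sqrt{m+1}\,\operatorname{Sym}(e_i\otimes\xi)$. On that level,
\begin{equation}\label{ccr}
c_i^*c_j=\delta_{i,j}+c_jc_i^*=\delta_{i,j}+\sum_{l=1}^m e_{ji}^{(l)},
\end{equation}
where the superscript indicates the tensor factor. By Wick's formula, the operators $c_i+c_{\bar\imath}^*$ have the same mixed moments in the vacuum $\Omega$ as the variables $z_i$.

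We now replace the levels above $p$ by those of a full Fock space. Set $\cF=\bigoplus_m\cF_m$, where
\[
\cF_m=\operatorname{Sym}^m(\C^I)\quad(m\le p),\qquad \cF_{m+1}=\C^I\otimes\cF_m\quad(m\ge p).
\]
Let $c_i$ act as before on $\cF_m$ for $m<p$, and by $\xi\mapsto e_i\otimes\xi$ for $m\ge p$. These operators are bounded. Put $T=\sum_i a_i\otimes c_i$, so that
\[
T+T^*=\sum_i a_i\otimes(c_i+c_{\bar\imath}^*).
\]
A product of at most $p$ creation and annihilation operators applied to $\Omega$ is unaffected by the modification. This proves (2).

The operator
\[
T^*(y\otimes1)T-\eta_a(y)\otimes1=\sum_{i,j}a_i^*ya_j\otimes(c_i^*c_j-\delta_{i,j})
\]
preserves the levels and vanishes on the levels $m\ge p$. On a level $m<p$, formula \eqref{ccr} shows that it is the restriction of a sum of $m$ amplifications of $K_a(y)$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
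Fix polynomials $P_1,\dots,P_n$ of degree at most $D$, where $D\ge1$, and fix $\varepsilon>0$. We find a self-adjoint $x\in A$ with
\begin{equation}\label{goal}
\|P_l(x)\|\le\|P_l(s)\|+2\varepsilon\qquad(l=1,\dots,n).
\end{equation}
Let $F$ and $\delta$ satisfy Lemma~\ref{toeplitz} for $\varepsilon$ and all the $P_l$.

\emph{Step 1: the family.} A simple unital $C^*$-algebra with a unique trace has the Dixmier property \cite{HZ}. Averaging the elements of $F$ one after another, we get unitaries $u_1,\dots,u_m\in A$ with $\|\frac1m\sum_\alpha u_\alpha^*yu_\alpha-\tau(y)1\|<\delta/4$ for all $y\in F$. Approximate them by contractions $v_\alpha\in\cA$ so that, for all $y\in F$,
\begin{equation}\label{dixmier}
\Big\|\frac1m\sum_\alpha v_\alpha^*yv_\alpha-\tau(y)1\Big\|\le\frac\delta4,\qquad
|\tau(y)|\,\Big\|\frac1m\sum_\alpha v_\alpha v_\alpha^*-1\Big\|\le\frac\delta4 .
\end{equation}
Let $E$ be the union of the supports of all $v_\alpha^*yv_\beta$ with $y\in F$. Let $\nu_k$ be given by (Cr) for this set $E$. For each $k$, define families $b$ and $a$ by
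\[
b_{(\alpha,g)}=\big(\nu_k(g)/m\big)^{1/2}v_\alpha\lambda(g),\qquad a_{(i,j)}=b_ib_j^* .
\]
Then $a_{(i,j)}^*=a_{(j,i)}$ and $\sum_jb_jb_j^*=\frac1m\sum_\alpha v_\alpha v_\alpha^*\le1$. By \eqref{dixmier}, $\|\eta_b(y)-\tau(y)1\|\le\delta/4$ for $y\in F$. Since $\eta_a(y)=\sum_jb_j\eta_b(y)b_j^*$, we obtain
\begin{equation}\label{eta}
\|\eta_a(y)-\tau(y)1\|\le\delta/2\qquad(y\in F).
\end{equation}

\emph{Step 2: crossing terms.} Writing $b_j$ for $b_j\otimes1$, we have $K_a(y)=\sum_{j,j'}b_jK_b(y)b_{j'}^*\otimes e_{j'j}$. For vectors $\xi=(\xi_j)$ and $\zeta=(\zeta_j)$, the Cauchy--Schwarz inequality and $\sum_j b_jb_j^*\le1$ give
\[
|\langle K_a(y)\xi,\zeta\rangle|=\Big|\sum_{j,j'}\langle K_b(y)b_{j'}^*\xi_j,\,b_j^*\zeta_{j'}\rangle\Big|\le\|K_b(y)\|\,\|\xi\|\,\|\zeta\| .
\]
Moreover, $K_b(y)$ is an $m\times m$ block matrix with blocks $\frac1mK_{\nu_k}(v_\alpha^*yv_\beta)$. Each block is a linear combination of the operators $K_{\nu_k}(\lambda(t))$, $t\in E$, with coefficients independent of $k$. Lemma~\ref{herz} with $\pi=\mathrm{id}$ and (Cr) now give
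\begin{equation}\label{Ksmall}
\|K_a(y)\|=O(k^{-N})\qquad\text{for all }y\in F\text{ and }N\in\N.
\end{equation}

\emph{Step 3: moments and norms.} Let $X_k$ be the random element associated with $a$ by Lemma~\ref{fock}. There is a finite $S$, independent of $k$, such that every $P_l(X_k)$ is supported in $S^k$. Let $C$ be the constant in (Mom) for $S$, and put $q=q_k=k(2k^2)^C$. If $w$ is supported in $S^k$, then $(w^*w)^k$ is supported in $S^{2k^2}$. Applying (Mom) to $(w^*w)^k$ gives
\begin{equation}\label{boost}
\|w\|\le2^{1/(2k)}\|w\|_{2q}.
\end{equation}

Apply Lemma~\ref{fock} with $p=2Dq$, which is polynomial in $k$. By \eqref{eta} and \eqref{Ksmall}, the operator $T$ satisfies the hypothesis of Lemma~\ref{toeplitz} once $k$ is large. Taking $W=(P_l^*P_l)^q$ in Lemma~\ref{fock}(2), we get
\[
\E\,\|P_l(X_k)\|_{2q}^{2q}\le\big(\|P_l(s)\|+\varepsilon\big)^{2q}.
\]
By Markov's inequality and \eqref{boost}, with probability at least $1/2$ we have
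\[
\|P_l(X_k)\|\le2^{1/(2k)}(2n)^{1/(2q)}\big(\|P_l(s)\|+\varepsilon\big)\qquad\text{for all }l.
\]
For large $k$ this proves \eqref{goal}.

\emph{Step 4: the embedding.} Choose an element $x$ as in \eqref{goal} for each $\varepsilon\le1$ and each finite set of polynomials containing the variable itself. This gives a bounded net $(x_\iota)$. For a cofinal ultrafilter $\mathcal U$, the rule $P(s)\mapsto[P(x_\iota)]_\iota$ is well defined and contractive. It extends to a unital $*$-homomorphism $A*C^*(1,s)\to A^{\mathcal U}$ that is diagonal on $A$.

Avitzour's theorem \cite{Av} says that a tracial reduced free product is simple with a unique trace if one factor contains a unitary $u$, and the other contains unitaries $v,w$, such that $u,v,w,v^*w$ all have trace zero. Property (Cr) forces $\Gamma\ne\{e\}$. So we may take $u=\lambda(g)$ with $g\neq e$, a Haar unitary $v\in C^*(1,s)$, and $w=v^2$. Our homomorphism is therefore injective and trace-preserving.
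\end{proof}

\section{Moments determine norms}

\begin{prop}\label{mom}
Every group in $\cC$ has {\rm(Mom)}.
\end{prop}

We first cut a linear group into pieces of controlled cardinality. The use of valuations and real specializations follows an idea of Guentner, Higson and Weinberger \cite{GHW}. The localization of norms in the subsequent proof is as in \cite{CTWY}. For a partition $\cP$, write $\cP(g)$ for the piece containing $g$.

\begin{lem}\label{partition}
Let $L=\langle S\rangle$ be a finitely generated linear group, and let $0<\varepsilon<1$. There is a constant $C$ such that, for every $k\ge2$, there is a random partition $\cP$ of $L$ whose pieces have at most $\exp(k^C)$ elements and which satisfies
\[
\Pr[S^kg\not\subset\cP(g)]\le\varepsilon\qquad\text{for all }g\in L.
\]
\end{lem}

\begin{proof}
\emph{Step 1: metric spaces.} Let $Y$ be a symmetric space of noncompact type or a Euclidean building. By Lang and Schlichenmaier \cite[\S\S2--3]{LS}, $Y$ has finite Nagata dimension. That is, there are $n$ and $c$ such that, for each $r>0$, we can write $Y=Y_0\cup\dots\cup Y_n$, where each $Y_i$ is the union of a family of sets of diameter at most $cr$ and mutual distances at least $r$.

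Given $\ell>0$ and $\delta\in(0,1)$, put $r=4(n+1)\ell/\delta$ and choose $\theta$ uniformly in $(0,r/2)$. Label $y\in Y$ by the least $i$ with $d(y,Y_i)<\theta$, together with the unique member $U$ of the $i$th family with $d(y,U)<\theta$. The labels define a partition into sets of diameter at most $(c+1)r$.

If $|\theta-d(y,Y_i)|>\ell$ for all $i$, then all points within distance $\ell$ of $y$ have the same label. So a given closed $\ell$-ball lies in a single piece with probability at least $1-\delta$.

\emph{Step 2: one representation.} Let $\mathbb K$ be $\R$ or a complete discretely valued field. The group $\SL_d(\mathbb K)$ acts isometrically on its symmetric space or Bruhat--Tits building $Y$. Let $o$ be the standard base point. By the Cartan decomposition, $d(o,go)$ and $\log\|g\|$ agree up to multiplicative constants.

Let $\rho:L\to\SL_d(\mathbb K)$ be a homomorphism with $\log\|\rho(g)\|\le b$ for $g\in S$, where $b\ge1$. The map $g\mapsto\rho(g)^{-1}o$ sends $S^kg$ into a ball of radius $O(bk)$ around the image of $g$. Pulling back the partition of Step 1, we get a random partition of $L$ with
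\begin{equation}\label{onerep}
\Pr[S^kg\not\subset\cP(g)]\le\delta,\qquad \log\|\rho(gh^{-1})\|\le c'bk/\delta\quad\text{whenever }\cP(g)=\cP(h).
\end{equation}
Here $c'$ depends only on $d$ and $\mathbb K$.

\emph{Step 3: valuations.} The field generated by the matrix entries of $L$ is a finite extension of a purely transcendental extension of the prime field. Restrict scalars, and then replace $g$ by $\operatorname{diag}(g,\det g^{-1})$. We may thus assume that $L\le\SL_d(\cO[1/f])$. Here $\cO$ is $\Z[T_1,\dots,T_m]$ or $\mathbb F_p[T_1,\dots,T_m]$, with $m\ge1$, and $0\ne f\in\cO$.

Consider the following finitely many discrete valuations on the fraction field of $\cO$: those defined by the prime factors of $f$ in $\cO$, and minus the total degree. Apply \eqref{onerep} to each completion, with the numbers $\delta$ summing to $\varepsilon/2$. Take the common refinement of the resulting partitions.

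There is then an integer $N$ with $1\le N=O(k)$ such that, if $g$ and $h$ lie in one piece, every entry $x$ of $gh^{-1}$ has all these valuations at least $-N$. Since $\cO$ has unique factorization,
\[
f^Nx\in\cO,\qquad\deg(f^Nx)\le D:=N(1+\deg f)=O(k).
\]
In characteristic $p$ this leaves at most $p^{d^2(D+1)^m}$ possibilities for $gh^{-1}$, which proves the lemma in that case.

\emph{Step 4: characteristic zero.} Fix a nondegenerate closed cube $J\subset\R^m$ on which $f$ does not vanish. Evaluation at $u\in J$ gives a homomorphism $\rho_u:L\to\SL_d(\R)$, and one constant $b$ works for all $u\in J$.

Let $G\subset J$ be the regular grid with $D+1$ points in each direction. Apply \eqref{onerep} to every $\rho_u$, $u\in G$, with $\delta=\varepsilon/(2|G|)$. Refine the partition of Step 3 by all these partitions. The total failure probability is at most $\varepsilon$.

For $g,h$ in one piece and $x$ an entry of $gh^{-1}$, we now have
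\[
|(f^Nx)(u)|\le\exp(O(k^{m+1}))\qquad(u\in G).
\]
The coefficients of the Lagrange interpolation polynomials of $G$ are bounded by $(c_JD)^{mD}$, where $c_J$ depends only on $J$. So the integer polynomial $f^Nx$, which has at most $(D+1)^m$ coefficients, has all its coefficients bounded by $\exp(O(k^{m+1}))$. This leaves at most $\exp(O(k^{2m+1}))$ possibilities for $gh^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
We work in $\Lambda=\langle S\rangle\le L_1\times\dots\times L_m\times R$. We may assume that $\Lambda$ projects onto each factor. Let $\Lambda_0$ be the kernel of $\Lambda\to L_1\times\dots\times L_m$.

Pull back the partitions of Lemma~\ref{partition} from the groups $L_i$ and take their common refinement. We get a random partition $\cP$ of $\Lambda$ with $\Pr[S^kg\not\subset\cP(g)]\le1/16$ for all $g$. Each piece meets at most $N=\exp(k^{C_0})$ cosets of $\Lambda_0$, for a constant $C_0$.

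Let $x$ be supported in $S^k$. Let $\beta$ be the supremum of $\|x\xi\|$ over unit vectors $\xi$ supported on at most $N$ cosets of $\Lambda_0$. We claim that
\begin{equation}\label{local}
\|x\|\le\tfrac43\beta .
\end{equation}
Let $\xi\in\ell^2\Lambda$ be any unit vector, and put $G=\{g:S^kg\subset\cP(g)\}$. Since $\E\|1_{\Lambda\setminus G}\xi\|^2\le1/16$, some realization of $\cP$ has $\|1_{\Lambda\setminus G}\xi\|\le1/4$. For each piece $Z$, the vector $x1_{G\cap Z}\xi$ is supported in $Z$. These vectors are orthogonal, so $\|x1_G\xi\|\le\beta$. Hence $\|x\xi\|\le\beta+\|x\|/4$, which gives \eqref{local}.

Next let $y\in\cA$ be supported in $S^n$, and let $\xi$ be supported on a single coset of $\Lambda_0$. Write $y=\sum_U y_U$ according to the cosets $U$ of $\Lambda_0$. The vectors $y_U\xi$ are supported on distinct cosets, and $|y_U\xi|$ is bounded pointwise by the convolution of the absolute values of the coefficients. The projection to $R$ is injective on every coset. So RD for $R$ gives $\|y_U\xi\|\le c(1+n)^\gamma\|y_U\|_2\|\xi\|$, and summing squares gives
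\[
\|y\xi\|\le c(1+n)^\gamma\|y\|_2\|\xi\| .
\]
If $\xi$ is supported on at most $N$ cosets, the same bound holds with an extra factor $\sqrt N$.

Take $y=(x^*x)^r$. Jensen's inequality gives $\|x\xi\|^{2r}\le\langle y\xi,\xi\rangle$ for unit vectors $\xi$, and $\|y\|_2=\|x\|_{4r}^{2r}$. Therefore
\[
\beta\le\big(c\sqrt N\,(1+2kr)^\gamma\big)^{1/(2r)}\|x\|_{4r}.
\]
For $r=k^{C_1}$ with $C_1$ a large enough integer, the first factor is at most $3/2$ for all $k\ge2$. Together with \eqref{local}, this proves (Mom) with $C=C_1+2$.
\end{proof}

\section{Crossing terms are small}

\begin{prop}\label{cr}
Every nonamenable group in $\cC$ has {\rm(Cr)}.
\end{prop}

We first reduce to two cases. Given a finite set $E\subset\Gamma$, choose a finitely generated nonamenable subgroup $\Lambda\supset E$. Embed it in a product as in the definition of $\cC$. Some coordinate projection $\pi$ has nonamenable image $Q=\pi(\Lambda)$, and $Q$ is linear or has RD.

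Suppose that measures on $S^k\subset Q$ witness (Cr) for $\pi(E)$. Lift $S$ to a finite set $\widetilde S\subset\Lambda$, and lift each measure by choosing a preimage in $\widetilde S^k$ of each point of its support. By Lemma~\ref{herz}, the lifted measures witness (Cr) for $E$. It therefore suffices to prove Lemmas~\ref{crRD} and~\ref{crlin} below.

\subsection{Groups with rapid decay}

\begin{lem}\label{rank}
Let $Q$ have RD with exponent $\gamma$. If $N_1,\dots,N_m\le Q$ are pairwise commuting, finitely generated and nonamenable, then $m\le2\gamma$.
\end{lem}

\begin{proof}
Put $M_i=N_i/Z(N_i)$, which is infinite. A relation $n_1\cdots n_m=e$ with $n_i\in N_i$ forces $n_i\in Z(N_i)$ for all $i$. So $N_1\cdots N_m$ maps onto $M_1\times\dots\times M_m$ with abelian kernel. Hence this direct product has RD with exponent $\gamma$.

We next show that each infinite group $M=\langle S\rangle$ contributes at least $1/2$ to the exponent; compare \cite{Ni}. Let $h=\sum_{g\in S}\lambda(g)$. Its powers have strictly increasing supports, so they are linearly independent. Let $p_0,\dots,p_k$ be the real orthonormal polynomials for the spectral measure of $h$. Since $\sum_jp_j^2$ has integral $k+1$, there is a point $u$ in the spectrum of $h$ with $\sum_jp_j(u)^2\ge k+1$. The element $x=\sum_jp_j(u)p_j(h)$ is supported in $S^k$, and
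\[
\|x\|\ge\sum_jp_j(u)^2=\|x\|_2^2\ge\sqrt{k+1}\,\|x\|_2 .
\]
Taking the tensor product of such elements for $M_1,\dots,M_m$ gives $(k+1)^{m/2}=O((1+k)^\gamma)$.
\end{proof}

The next argument is of a kind familiar from the theory of inner amenable groups; see \cite{TD}.

\begin{lem}\label{gap}
Let $Q=\langle S\rangle$ be nonamenable with RD, and let $\mu$ be the uniform measure on $S$. There is $\rho<1$ such that, for all $n$ and all subgroups $H\le Q$,
\[
\mu^{*n}(H)\le\rho^n\ \text{ if $H$ is amenable},\qquad\mu^{*n}(C_Q(H))\le\rho^n\ \text{ if $H$ is nonamenable}.
\]
\end{lem}

\begin{proof}
If $H$ is amenable, then $\mu^{*n}(H)\le\|\lambda_{Q/H}(\mu)\|^n\le\|\lambda_Q(\mu)\|^n$. Also $\|\lambda_Q(\mu)\|<1$ by Kesten's theorem.

For the second inequality, let $Y$ be the set of finite tuples in $Q$ that generate nonamenable subgroups. Let $Q$ act on $Y$ by conjugation. We claim that $Y$ has no invariant mean.

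By Lemma~\ref{rank}, choose pairwise commuting finitely generated nonamenable subgroups $N_1,\dots,N_m$ with $m\ge1$ maximal. Let $Y_i$ be the set of $y\in Y$ whose stabilizer in $N_i$ is amenable. Suppose that some $y$ lies in no $Y_i$. Then each $N_i$ contains a finitely generated nonamenable subgroup $N_i'$ commuting with $y$, and $N_1',\dots,N_m',\langle y\rangle$ contradict maximality. Thus $Y=\bigcup_iY_i$.

An invariant mean on $Y$ would give positive mass to some $Y_i$. Then $N_i$ would preserve a mean on the $N_i$-set $Y_i$, whose stabilizers are amenable. This would make $N_i$ amenable, so the claim holds.

It follows that the representation $\pi$ of $Q$ on $\ell^2Y$ has no almost invariant vectors. Since $\mu(e)>0$, we get $\|\pi(\mu)\|<1$. A nonamenable subgroup $H$ contains the entries of some $y\in Y$, and then
\[
\mu^{*n}(C_Q(H))\le\langle\pi(\mu)^n\delta_y,\delta_y\rangle\le\|\pi(\mu)\|^n.\qedhere
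\]
\end{proof}

\begin{lem}\label{crRD}
A finitely generated nonamenable group $Q$ with RD has {\rm(Cr)}.
\end{lem}

\begin{proof}
Take $\mu$ and $\rho$ from Lemma~\ref{gap}, and put $\nu=\nu_k=\mu^{*k}$. Fix $t\in Q$ of word length $|t|$, and let $K=K_\nu(\lambda(t))$. With $\Phi(a)=\sum_h\nu(h)\lambda(h^{-1}ah)$, we have
\[
K^*K=\sum_{g,g'}\sqrt{\nu(g)\nu(g')}\;\Phi(t^{-1}g'g^{-1}t)\otimes e_{g'g}.
\]
The norm of an operator matrix is at most the $\ell^2$-norm of the norms of its entries. Also, $\|\Phi(a)\|_2^2$ is the probability that $h'h^{-1}$ commutes with $a$, for independent $h,h'$ of law $\nu$. So \eqref{RD} gives
\begin{equation}\label{Kfour}
\kappa(\nu,t)^4\le\sum_{g,g'}\nu(g)\nu(g')\|\Phi(t^{-1}g'g^{-1}t)\|^2\le c^2(1+4k+2|t|)^{2\gamma}\,\theta_k .
\end{equation}
Here $\theta_k$ is the probability that $b$ commutes with $t^{-1}wt$, for independent $b,w$ of law $\mu^{*2k}$.

Let $r=\lceil\sqrt k\rceil$. Let $b,w_1,\dots,w_r$ be independent of law $\mu^{*2k}$, and put $H_i=\langle w_1,\dots,w_i\rangle$. Conditioning on $b$ and using Jensen's inequality, and then using Lemma~\ref{gap}, we get
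\[
\theta_k^r\le\Pr[b\in C_Q(t^{-1}H_rt)]\le\rho^{2k}+\Pr[H_r\text{ is amenable}].
\]

Suppose that $H_r$ is amenable and that $w_i\notin H_{i-1}$ for all $i$. Then (D) and \eqref{poly} give $2^r\le c^2(1+2kr)^{2\gamma}$, which is false for large $k$. So, for large $k$,
\[
\Pr[H_r\text{ is amenable}]\le\sum_{i=1}^r\Pr[H_{i-1}\text{ is amenable and }w_i\in H_{i-1}]\le r\rho^{2k}.
\]
Thus $\theta_k\le(r+1)^{1/r}\rho^{2k/r}\le2\rho^{\sqrt k}$ for large $k$. Now \eqref{Kfour} proves (Cr).
\end{proof}

\subsection{Linear groups}

\begin{lem}\label{crlin}
A finitely generated nonamenable linear group $Q$ has {\rm(Cr)}.
\end{lem}

\begin{proof}
The group $Q$ is not virtually solvable. We use the standard reduction from the proof of the Tits alternative \cite{Ti}. It provides a finite-index subgroup $Q_0\le Q$ and an irreducible representation of $Q_0$ on a vector space $V$ over a local field, with $2\le\dim V<\infty$. The image of this representation has connected Zariski closure and contains a proximal element $z$, meaning one with a unique eigenvalue of largest modulus, which is simple. Passing to the normal core of $Q_0$ and to a power of $z$, we may assume that $Q_0$ is normal in $Q$.

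Give the compact space $\PV$ its standard metric $d([u],[v])=\|u\wedge v\|/(\|u\|\|v\|)$, which is bounded by $1$. Each element of $Q_0$ acts by a Lipschitz map. Let $x_0$ be the attracting point of $z$ and $H$ its repelling hyperplane. On every compact subset of $\PV\setminus H$, the maps $z^N$ converge uniformly to $x_0$, and their Lipschitz constants tend to $0$.

\emph{Step 1: a contracting family.} For a point $y$ and a proper projective subspace $W$, the set $\{b\in Q_0:by\in W\}$ is Zariski closed, and it is proper by irreducibility. By connectedness, finitely many such sets do not cover $Q_0$. So there is $c_1\in Q_0$ with $x_1:=c_1x_0\notin H\cup\{x_0\}$. Put $c_0=e$. For the same reason, each $y\in\PV$ admits $b\in Q_0$ with $by,bx_0,bx_1\notin H$.

By compactness, there are $b_1,\dots,b_n\in Q_0$, a compact set $U\subset\PV\setminus H$, and disjoint closed balls $D_0,D_1$ around $x_0,x_1$ such that, with $D=D_0\cup D_1$,
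\[
\PV=\bigcup_ib_i^{-1}U,\qquad b_iD\subset U\quad\text{for all }i.
\]
Put $z_{\epsilon,i}=c_\epsilon z^Nb_i$ for $\epsilon\in\{0,1\}$ and $1\le i\le n$. For a fixed large $N$, each $z_{\epsilon,i}$ maps the set $b_i^{-1}U\supset D$ into $D_\epsilon$ and is $\frac12$-Lipschitz on $D$.

Let $w_j$ be a product of $j$ independent factors $z_{\epsilon,i}$, with $(\epsilon,i)$ uniformly distributed. Each factor moves a given point into $D$ with probability at least $1/n$, and all factors preserve $D$. Hence
\begin{equation}\label{enter}
\operatorname{diam}(w_jD)\le2^{-j},\qquad\Pr[w_jy\notin D]\le(1-1/n)^j\quad\text{for all }y\in\PV.
\end{equation}

\emph{Step 2: non-concentration.} Choose $0<r<d(D_0,D_1)$ with $r\operatorname{Lip}(z_{\epsilon,i}^{-1})\le1$ for all $\epsilon,i$. Put
\[
p_j=\sup\{\Pr[w_jy\in B]:\ y\in\PV,\ \operatorname{diam}B\le r^j\}.
\]
For $j\ge1$, write $w_j=z_{\epsilon,i}w_{j-1}$ with independent factors. If $w_{j-1}y\in D$, then $w_jy\in D_\epsilon$. A set $B$ of diameter at most $r^j$ meets at most one of $D_0,D_1$, and $\operatorname{diam}(z_{\epsilon,i}^{-1}B)\le r^{j-1}$. Therefore
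\[
p_j\le(1-1/n)^{j-1}+\tfrac12p_{j-1},
\]
so $p_j$ decays exponentially.

\emph{Step 3: the measures.} Let $E=\{t_1,\dots,t_m\}\subset Q$. Let $M$ be an integer, to be chosen independently of $k$. Define $\nu_k$ as the law of
\begin{equation}\label{law}
h=h_1ww',\qquad h_1=\prod_{l=1}^m t_lw^{(l)}t_l^{-1}.
\end{equation}
Here $w^{(1)},\dots,w^{(m)},w'$ are copies of $w_k$, the element $w$ is a copy of $w_{Mk}$, and all are independent. Then $\nu_k$ is supported in $Q_0\cap S^k$ for a fixed finite $S$. Attach to the sample \eqref{law} the set $B_h=h_1wD$. Since $h^{-1}B_h=w'^{-1}D$, estimate \eqref{enter} gives
\begin{equation}\label{first}
\Pr_h[hy\notin B_h]\le(1-1/n)^k\qquad\text{for all }y\in\PV.
\end{equation}

Let $g$ be an independent sample of the form \eqref{law}, and let $t=t_l\in E$. Then $t^{-1}gt=\alpha v\beta$, where $v$ is the factor $w^{(l)}$ of $g$, and the pair $\alpha,\beta\in Q_0$ is independent of $v$. The element $\alpha^{-1}h_1$ is a product of at most $2mk$ elements from a fixed finite subset of $Q_0$. So it is $L^k$-Lipschitz, for a constant $L$ independent of $k$ and $M$.

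Choose $M$ with $L2^{-M}\le r$. Then $\operatorname{diam}(\alpha^{-1}B_h)\le r^k$. Conditioning on $\alpha$ and $\beta$, we obtain
\begin{equation}\label{second}
\Pr_g[t^{-1}gt\,y\in B_h]\le p_k\qquad\text{for all $y\in\PV$ and all samples }h.
\end{equation}

\emph{Step 4: the norm.} Using coset representatives, choose a map $\phi:Q\to\PV$ that is equivariant for left multiplication by $Q_0$. For $B\subset\PV$, let $\Pi(B)$ be the projection of $\ell^2Q$ onto $\ell^2(\phi^{-1}B)$. Then $\Pi(B)\lambda(u)=\lambda(u)\Pi(u^{-1}B)$ for $u\in Q_0$.

Since $g^{-1}th=t\,(t^{-1}gt)^{-1}h$, the number $\kappa(\nu_k,t)$ is the supremum of
\[
\big|\E_{g,h}\langle\lambda(h)\xi(g),\ \lambda(t^{-1}gt)\zeta(h)\rangle\big|
\]
over unit vectors $\xi,\zeta\in L^2(\nu_k;\ell^2Q)$. Averaging first over $h$ with \eqref{first}, and respectively first over $g$ with \eqref{second}, gives
\[
\E\|(1-\Pi(B_h))\lambda(h)\xi(g)\|^2\le(1-1/n)^k,\qquad\E\|\Pi(B_h)\lambda(t^{-1}gt)\zeta(h)\|^2\le p_k .
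\]
Insert $1=(1-\Pi(B_h))+\Pi(B_h)$ in the inner product and apply the Cauchy--Schwarz inequality. This yields
\[
\kappa(\nu_k,t)\le(1-1/n)^{k/2}+p_k^{1/2},
\]
which decays exponentially in $k$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{A}]
A selfless tracial algebra is simple and has a unique trace \cite[Theorem 3.1]{Ro}. The converse follows from Theorem~\ref{criterion} and Propositions~\ref{mom} and~\ref{cr}.

For the last assertion, note that a nontrivial $C^*$-simple group is nonamenable. By Bryder and Kennedy \cite{BK}, all its reduced twisted algebras are simple and have a unique trace.
\end{proof}

For Theorem~\ref{B}, it remains to deduce uniqueness of the trace and simplicity from factoriality. In the rest of this section, $\Gamma=\langle S\rangle$ is finitely generated and has RD.

\begin{lem}\label{icc}
If $\Gamma$ has a nontrivial amenable normal subgroup $N$, then it has a nontrivial finite conjugacy class.
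\end{lem}

\begin{proof}
Take $t\in N\setminus\{e\}$ and put $H_n=\langle gtg^{-1}:g\in S^n\rangle$. Suppose these groups increase strictly. For each $n\ge1$, choose $w_n\in H_n\setminus H_{n-1}$ of length at most $2n+|t|$. By (D), the group $N$ then has at least $2^r$ elements of length at most $r(2r+|t|)$, for every $r$. This contradicts \eqref{poly}.

So $H:=H_n=H_{n+1}$ for some $n$, and $H$ is normal in $\Gamma$. It is finitely generated and has polynomial growth by \eqref{poly}. By Gromov's theorem it is virtually nilpotent. If $H$ is finite, then $t$ has a finite conjugacy class.

Otherwise $H$ has a characteristic torsion-free nilpotent subgroup of finite index. The centre $Z\cong\Z^d$ of that subgroup is nontrivial and normal in $\Gamma$. For $g\in\Gamma$, the solvable group $\langle Z,g\rangle$ has polynomial growth by \eqref{poly}. So every eigenvalue $\omega$ of $g$ on $Z$ satisfies $|\omega|\le1$, because a larger eigenvalue would give exponential growth.

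If $g$ acts trivially on $Z/3Z$, then $(\omega-1)/3$ is an algebraic integer all of whose conjugates have modulus at most $2/3$. Hence $\omega=1$. Thus a finite-index subgroup of $\Gamma$ acts on $Z$ by unipotent matrices. By Kolchin's theorem it fixes a nonzero vector of $Z$, and this vector has a finite conjugacy class in $\Gamma$.
\end{proof}

\begin{lem}\label{trace}
If $L(\Gamma,\sigma)$ is a factor, then $A=C_r^*(\Gamma,\sigma)$ has a unique trace.
\end{lem}

\begin{proof}
Let $(F_\alpha)$ be the upper FC-series of $\Gamma$. Thus $F_0=\{e\}$, the group $F_{\alpha+1}/F_\alpha$ is the union of the finite conjugacy classes of $\Gamma/F_\alpha$, and we take unions at limit ordinals. The last term $F$ is amenable. The quotient $\Gamma/F$ has RD and no nontrivial finite conjugacy class. By Lemma~\ref{icc}, $F$ is the amenable radical of $\Gamma$.

Let $\varphi$ be a trace on $A$, with GNS representation $\pi$. The function $g\mapsto|\varphi(\lambda(g))|^2$ is conjugation invariant and is a normalized diagonal coefficient of $\pi\otimes\bar\pi$. This representation is weakly contained in $\lambda\otimes\bar\pi$, which is a multiple of the untwisted regular representation. So the function defines a trace on $C_r^*(\Gamma)$. Every such trace vanishes off the amenable radical \cite[Theorem 4.1]{BKKO}. Hence $\varphi(\lambda(g))=0$ for $g\notin F$.

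We show by transfinite induction that $\varphi(\lambda(g))=0$ on $F_\alpha\setminus\{e\}$, as in \cite{BO}. First let $e\ne g\in F_1$. Kleppner's criterion for factoriality \cite{Kl} gives an element $h$ commuting with $g$ such that $\sigma(g,h)\ne\sigma(h,g)$. Conjugation by $\lambda(h)$ multiplies $\lambda(g)$ by a scalar other than $1$, so $\varphi(\lambda(g))=0$.

Limit stages are immediate. Let $g\in F_{\alpha+1}\setminus F_\alpha$ with $\alpha\ge1$. Its conjugacy class is infinite and meets only finitely many cosets of $F_\alpha$. So infinitely many distinct conjugates $g_n$ lie in one coset. By the induction hypothesis, the vectors $\lambda(g_n)$ are orthonormal in $L^2(A,\varphi)$. Their inner products with $1$ all have modulus $|\varphi(\lambda(g))|$. Bessel's inequality forces $\varphi(\lambda(g))=0$. Thus $\varphi=\tau$.
\end{proof}

For the trivial cocycle, the next lemma is equivalent to the theorem of \cite{BGK}. We give a short proof that allows a twist.

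\begin{lem}\label{simple}
If $A=C_r^*(\Gamma,\sigma)$ has a unique trace, then $A$ is simple.
\end{lem}

\begin{proof}
Suppose that $\pi:A\to B$ is a quotient map with $B\ne0$ and nonzero kernel. Since the unique trace of $A$ is faithful, $B$ has no trace. By \cite[Lemma 2.1]{Ha}, there are then $y_1,\dots,y_n\in B$ with $\sum y_i^*y_i=1$ and $\|\sum y_iy_i^*\|<1$.

Lift the row $(y_1,\dots,y_n)$ without increasing its norm, and approximate its entries in $\cA$. We get $b_1,\dots,b_n\in\cA$, supported in some $S^\ell$, and numbers $0<\alpha<\beta$ with
\[
\sum_ib_ib_i^*\le\alpha1,\qquad\sum_i\pi(b_i^*b_i)\ge\beta1 .
\]
For a word $w=i_1\dots i_k$, put $b_w=b_{i_1}\cdots b_{i_k}$. By induction, $\sum_wb_wb_w^*\le\alpha^k1$ and $\sum_w\pi(b_w^*b_w)\ge\beta^k1$, where the sums run over words of length $k$. Using \eqref{RD},
\[
\beta^k\le\sum_w\|b_w\|^2\le c^2(1+\ell k)^{2\gamma}\sum_w\tau(b_wb_w^*)\le c^2(1+\ell k)^{2\gamma}\alpha^k .
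\]
This is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $A$ is selfless, then $\tau$ is its unique trace. In particular $\tau$ is extremal, so $L(\Gamma,\sigma)$ is a factor. Conversely, suppose that $\Gamma$ is nonamenable and $L(\Gamma,\sigma)$ is a factor. Then $A$ is simple with a unique trace by Lemmas~\ref{trace} and~\ref{simple}, and it is selfless by Theorem~\ref{A}. This proves (1).

For (2), recall that $L(\Gamma)$ is a factor exactly when $\Gamma$ is ICC. So selflessness implies ICC. A nontrivial ICC group with RD is nonamenable by Lemma~\ref{icc}, so (1) gives the converse.
\end{proof}

\end{document}
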